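\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\ue}{u^\varepsilon}
\newcommand{\gb}{\bar g}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\sn}{\hfill$\square$\medskip}

\begin{document}

\title[Oscillating Dirichlet conditions in ergodic media]{On oscillating Dirichlet boundary conditions for nondivergence elliptic equations in stationary ergodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly elliptic equations in nondivergence form whose coefficients and Dirichlet data are both random and oscillate at the same small scale. We identify the limiting boundary condition under stationarity and ergodicity alone. For convex fully nonlinear equations, the bounded solution in a half-space has almost surely a limit far from the boundary, and homogenization follows in half-spaces and convex polytopes. In smooth domains, (i) linear equations homogenize as soon as almost every normal is an ergodic direction, while (ii) Pucci's equation in a disc may fail to homogenize. The key step is an estimate, valid for every linear uniformly elliptic operator, which shows that its distance to constant coefficient operators is square summable over the scales.
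\end{abstract}

\maketitle

\section{Introduction}

This article deals with the behavior, as $\e\to0$, of the solutions of
\begin{equation}\label{hom}
\left\{\begin{array}{rcll}
\tilde F(D^2\ue,\e^{-1}x,\omega)&=&0&\hbox{in }\OO,\\
\ue&=&g(\e^{-1}x,x,\omega)&\hbox{on }\partial\OO,
\end{array}\right.
\end{equation}
where $\OO$ is a domain of $\R^N$, $N\ge2$, and $\omega$ belongs to a probability space. The function $\tilde F(M,y,\omega)$ is convex and uniformly elliptic in the symmetric matrix $M\in S^N$. Both $\tilde F$ and $g$ are stationary and ergodic in the fast variable $y$. They may be correlated in any way, and no mixing condition is assumed.

When $g$ does not oscillate, homogenization in this generality is due to Papanicolaou and Varadhan \cite{PV} for linear equations and to Caffarelli, Souganidis and Wang \cite{CSW} for nonlinear ones. Our purpose is to obtain the corresponding theory for the boundary condition.

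For periodic media, Barles and Mironescu \cite{BM} identified the limiting condition in half-spaces. They allowed the equation to depend on $y$ only when the problem is periodic along the boundary, and they raised the question of smooth domains. Feldman \cite{F} treated irrational directions and general domains; see also Lee and Yoo \cite{LY}, Feldman and Kim \cite{FK} and, for systems in divergence form, G\'erard-Varet and Masmoudi \cite{GVM}. For random media, the closest work is that of Feldman, Kim and Souganidis \cite{FKS}. They prove homogenization, with a rate, for a \emph{deterministic} operator $F(D^2u)$ and data satisfying a \emph{quantitative mixing condition}. They state as open the case in which the second order term and the data both oscillate randomly, and they point out that no boundary analogue of the method of \cite{CSW} is known. Boundary layers for random operators in divergence form are estimated in \cite{BFJR}.

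As in \cite{BM}, a blow-up at a boundary point leads to the problem
\begin{equation}\label{cell}
\left\{\begin{array}{rcll}
F(D^2v,y,\omega)&=&0&\hbox{in }P:=\{y:\ y\cdot e>0\},\\
v&=&\psi(y,\omega)&\hbox{on }\partial P,
\end{array}\right.
\end{equation}
where $|e|=1$. Our main result (Theorem~\ref{tail}) is that $v(Re)$ converges almost surely as $R\to+\infty$. In an ergodic medium the limit is deterministic, except for countably many directions $e$. This gives the homogenization of (\ref{hom}) in half-spaces and convex polytopes (Theorem~\ref{flat}). In smooth domains there are two different answers. Linear equations homogenize (Theorem~\ref{smooth}). Convex equations need not, even in a disc and with a deterministic operator (Theorem~\ref{counter}), in contrast with the periodic and mixing cases of \cite{F,FKS}. We do not treat operators which are neither convex nor concave, nor the singular first order terms allowed in \cite{BM}.

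The difficulty is that neither the compactness used in \cite{BM,F} nor the concentration inequalities of \cite{FKS} are available. Interior homogenization shows that the equation is close to the homogenized one at height $2^j$. But the errors may tend to $0$ arbitrarily slowly, and they accumulate over $j$. Such an accumulation can make harmonic measure singular, even for linear equations \cite{Wu}.

We therefore do not use the homogenized operator in the boundary layer. By convexity, $v$ is a subsolution of a linear equation $\tr(A(y)D^2v)=0$. At each scale we compare $A$ with its average at that scale, weighted by a solution of the adjoint equation. These averages behave like a bounded martingale, so the errors are square summable after integration in space. Stationarity, in the normal direction as well, turns this into a bound above a given hyperplane. Square summability is enough, by an argument modelled on that of Kenig and Pipher \cite{KP} for operators satisfying a Carleson condition (see also \cite{FKP}).

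Section~\ref{s-cell} contains the study of (\ref{cell}), and Section~\ref{s-flat} its application to domains with flat faces. Section~\ref{s-ex} gives examples and the counterexample. The last section treats linear equations in smooth domains.

\section{The Dirichlet problem in a half-space}\label{s-cell}

We fix a standard probability space $\Omega$ with a measurable, measure preserving action $(\tau_y)_{y\in\R^N}$. A measurable function is \emph{stationary} if $f(y+z,\omega)=f(y,\tau_z\omega)$. We denote by $\mathcal I_e$ the $\sigma$-field of events which are invariant under $\{\tau_y:\ y\cdot e=0\}$, and we call $e$ an \emph{ergodic direction} if $\mathcal I_e$ is trivial. If the whole action is ergodic, all but countably many directions are ergodic (see Section~\ref{s-ex}).

The datum $\psi$ is bounded, stationary and uniformly continuous in $y$, uniformly in $\omega$. On $F$ we make the following assumptions, with constants $K>0$ and $0<\lambda\le\Lambda$.

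\medskip
\noindent(F0)\quad $F(M,\cdot,\cdot)$ is stationary for every $M\in S^N$.

\medskip
\noindent(F1)\quad $|F(M,y_1,\omega)-F(M,y_2,\omega)|\le K|y_1-y_2|(1+\|M\|)$.

\medskip
\noindent(F2)\quad $\lambda\tr M'\le F(M,y,\omega)-F(M+M',y,\omega)\le\Lambda\tr M'$ if $M'\ge0$.

\medskip
\noindent(F3)\quad $F$ is convex and positively homogeneous of degree one in $M$.

\begin{thm}\label{tail}
Assume (F0)--(F3). For every unit vector $e$, Problem (\ref{cell}) has a unique bounded solution $v$. There is an $\mathcal I_e$-measurable random variable $\mu(\psi,F,e)$ such that, almost surely,
$$v(Ry,\omega)\longrightarrow\mu(\psi,F,e)\quad\hbox{as }R\to+\infty,\hbox{ locally uniformly for }y\in P.$$
In particular $\mu(\psi,F,e)$ is a constant if $e$ is ergodic.
\end{thm}

We first explain the role of (F3). Homogeneity is produced by the blow-up, and concave operators reduce to convex ones by changing $v$ into $-v$. Convexity provides a linear minorant. Let $\A:=\{a\in S^N:\ \lambda I\le a\le\Lambda I\}$, let $\mathcal N$ be the standard Gaussian measure on $S^N$, and set
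$$A(y,\omega):=-\int_{S^N}M\,F(M,y,\omega)\,d\mathcal N(M)=-\int_{S^N}D_MF(M,y,\omega)\,d\mathcal N(M).$$
By the first formula, $A$ is stationary and Lipschitz in $y$. By the second, $A\in\A$ and $F(M,y,\omega)\ge-\tr(A(y,\omega)M)$, because a sublinear function lies above each of its differentials. Hence solutions of (\ref{cell}) satisfy
\begin{equation}\label{sub}
Lv:=\tr(A(y,\omega)D^2v)\ge0 .
\end{equation}

We use freely the theory in \cite{CC}. Solutions of our convex equations are $C^2$ in the interior. Solutions of $F=0$, and their differences, belong to the class $\mathcal S$ of functions with $\mathcal M^-(D^2u)\le0\le\mathcal M^+(D^2u)$, where $\mathcal M^\pm$ are Pucci's operators. In this class one has the Harnack inequality, the local maximum principle, boundary barriers, and interior $C^{\alpha}$ estimates for some $\alpha\in(0,1)$, which we now fix.

Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $N,\lambda,\Lambda$. We write $\avg$ for a Lebesgue average and $B$ for the unit ball. For a signed measure $\nu$ on $\bar B$, we set
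$$\|\nu\|_*:=\sup\{\nu(w):\ \|w\|_{C^\alpha(\bar B)}\le1\}.$$

The proof rests on a mean value inequality for (\ref{sub}). Let $d(z):=1-|z|^2$ and $V:=K_0d^{-2}$, where $K_0=K_0(N,\Lambda)$ is so large that
$$Vd^{-N-1}-\tr\big(aD^2(d^{-N-1})\big)\ge d^{-N-3}\quad\hbox{in $B$, for all }a\in\A .$$
Given a Lipschitz field $a:\bar B\to\A$, put $L_a:=\tr(aD^2\cdot)$. Let $\G$ be the increasing limit, as $s\uparrow1$, of the Green functions of $V-L_a$ in $B_s$ which represent the value at $0$. The above barrier and the Alexandrov--Bakelman--Pucci (ABP) estimate give
\begin{equation}\label{green}
\int_B\G\,d^{-N-3}\le1,\qquad\int_{B_s}\G\le Cs .
\end{equation}
The barrier also bounds the boundary term of the representation formula in $B_s$ by $(1-s^2)^{N+1}\|u\|_\infty$. Therefore
\begin{equation}\label{rep}
u(0)=\int_B\G\,(Vu-L_au)
\end{equation}
for every bounded $u\in C^2(B)$ such that $|L_au|/V$ is bounded, or $L_au\ge0$.

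It follows that $\pi[a]:=V\G\,dz$ is a probability measure with barycenter $0$. Moreover $u(0)\le\pi[a](u)$ if $L_au\ge0$, with equality if $L_au=0$. If $a$ is constant, comparison with a constant potential in $B_{3/4}$ shows that $\pi[a]\ge c\,dz$ on $B_{1/2}$.

With $\Gamma:=\exp(30)$, we define $\pi_{x,r}:=\pi[A(x+r\,\cdot)]$ and
$$b(x,r):=\inf_{a\in\A}\ \avg_{y\in B_{\Gamma r}(x)}\ \sup_{r/\Gamma\le s\le\Gamma r}\|\pi_{y,s}-\pi[a]\|_* .$$
This number measures how far $L$ is from a constant coefficient operator, near $x$ and at scale $r$. Our first lemma is deterministic.

\begin{lemma}\label{carleson}
For every Lipschitz field $A:\R^N\to\A$ and every $R>0$,
$$\int_0^R\int_{B_R}b(x,r)^2\,dx\,\frac{dr}r\le CR^N .$$
The constant does not depend on the Lipschitz norm of $A$.
\end{lemma}

If $A$ is stationary, so is $b(\cdot,r)$. Taking expectations and letting $R\to\infty$, we get
\begin{equation}\label{Eb}
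\int_0^\infty\E\,b(0,r)^2\,\frac{dr}r\le C .
\end{equation}

The second lemma, also deterministic, says what such a bound is good for. We choose coordinates in which $e=e_N$ and write $x=(x',t)$. Let $H_\rho(x)\subset P$ be the ball of center $x$ and radius $\rho$ for the hyperbolic metric $|dx|/t$. Note that $x+tz\in H_1(x)$ if $|z|\le1/2$. For $0<\kappa<1/2$, let $\mathcal K$ be the compact set of probability measures on $\bar B_{1/2}$ which have barycenter $0$ and dominate $\kappa\,dz$ on $B_\kappa$.

Given a measurable family $(\nu_x)_{x\in P}$ of probability measures on $\bar B_{1/2}$, a continuous function $w:P\to[0,1]$ and a function $0\le\zeta\in C^2_c(P)$, we set
\begin{gather*}
\D w(x):=\int\big(w(x+tz)-w(x)\big)\,\nu_x(dz),\qquad
\beta(x):=\min_{\nu\in\mathcal K}\ \avg_{y\in H_{20}(x)}\|\nu_y-\nu\|_*,\\
p(x)^2:=\int_{B_\kappa}|w(x+tz)-w(x)|^2dz,\qquad q(x):=t^\alpha[w]_{C^\alpha(H_{20}(x))},\\
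\zeta^*(x):=\sup_{y\in H_{30}(x)}\big(y_N|D\zeta(y)|+y_N^2|D^2\zeta(y)|\big).
\end{gather*}

\begin{lemma}\label{flux}
Assume that
\begin{equation}\label{hyp}
\D w\ge0\qquad\hbox{and}\qquad q(x)^2\le C_0\avg_{H_{21}(x)}p^2\quad\hbox{for all }x.
\end{equation}
Then there are $C=C(N,\alpha,\kappa,C_0)$ and a function $k:P\to[1/C,C]$ such that
\begin{gather}
\int\zeta q^2\,\frac{dx}t\le C\int(\zeta\beta^2+\zeta^*)\,\frac{dx}t,\label{fa}\\
\Big|\int w\,\partial_t\zeta\,dx-\int k\,\zeta\,\D w\,\frac{dx}t\Big|\le C\int q\,(\zeta\beta+\zeta^*)\,\frac{dx}t .\label{fb}
\end{gather}
Only the points within hyperbolic distance $100$ of the support of $\zeta$ are involved.
\end{lemma}

We admit the two lemmas for the moment.

\medskip
\noindent{\bf Proof of Theorem~\ref{tail}.} We may assume that $0\le\psi\le1$.

\smallskip
\noindent{\bf Step 1: existence and uniqueness.} A solution with values in $[0,1]$ is obtained as a limit of solutions in half-balls. If $W\in\mathcal S$ is bounded and vanishes on $\partial P$, the boundary H\"older estimate in $B_R\cap P$ gives $|W(y)|\le C\|W\|_\infty(|y|/R)^{c}$, so $W=0$. The same barrier gives the comparison principle for bounded solutions. By uniqueness, $v$ is stationary under the translations parallel to $\partial P$.

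\smallskip
\noindent{\bf Step 2: estimates in mean.} We apply Lemma~\ref{flux} to $w=v$, taking for $\nu_x$ the image of $\pi_{x,t/2}$ under $z\mapsto z/2$. For small $\kappa$, the image of $\pi[a]$ is in $\mathcal K$ for all $a\in\A$, so that $\beta(x)\le Cb(x,t)$.

By (\ref{sub}), $\D v\ge0$. The local maximum principle for $\pm(v-v(y))$ and the H\"older estimate give
$$y_N^\alpha[v]_{C^\alpha(B_{\kappa y_N/4}(y))}\le Cp(y).$$
Covering $H_{20}(x)$ by a bounded number of small balls, and averaging over $y$ in each of them, we obtain (\ref{hyp}). In particular $q\le C$.

Fix a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\varphi\in C_c^\infty(\R^{N-1})$ be radially nonincreasing with integral $1$. For $T\ge2s>0$, we take
$$\zeta(x):=T^{1-N}\varphi(x'/T)\,\big(\chi(t/s)-\chi(t/T)\big).$$
Then $|\int v\,\partial_t\zeta|\le1$ and
\begin{equation}\label{zstar}
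\zeta^*(x)\le CT^{1-N}\mathbf 1_{\{|x|\le CT\}}\big(\mathbf 1_{\{s/C\le t\le Cs\}}+t/T\big),
\end{equation}
so that $\int\zeta^*dx/t\le C$. The functions $q,\beta,\D v$ are stationary in $x'$. We take expectations in (\ref{fa}), and then in (\ref{fb}) after using $k\ge1/C$. By (\ref{Eb}), letting $s\to0$ and $T\to\infty$,
\begin{equation}\label{mean}
\E\int_0^\infty\big(q^2+\beta^2+\D v\big)(te)\,\frac{dt}t\le C .
\end{equation}

Hence $\E\sum_{j\ge0}\int_{\mathcal C}q(2^jx)^2dx<\infty$ for every compact $\mathcal C\subset P$. Almost surely, the H\"older seminorm of $v(T\cdot)$ therefore tends to $0$ on every compact subset of $P$. That is,
\begin{equation}\label{osc}
q(Tx)\to0,\quad v(Tx)-v(Te)\to0\quad\hbox{as $T\to\infty$, locally uniformly in }P.
\end{equation}

\noindent{\bf Step 3: almost sure convergence.} With $v_s(x'):=\int v(x',st)\chi'(t)\,dt$, we have
$$\int v\,\partial_t\zeta=T^{1-N}\int\varphi(x'/T)\,v_s(x')\,dx'-\int\varphi(x')\chi'(t)\,v(Tx)\,dx .$$
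We fix $s$ and let $T\to\infty$. By Wiener's ergodic theorem, the first integral converges almost surely to $\mu_s:=\E[v_s(0)\,|\,\mathcal I_e]$. By (\ref{osc}), the second one is $v(Te)+o(1)$.

In (\ref{fb}), the term $t/T$ of (\ref{zstar}) contributes at most $C\int_{P\cap B_C}q(Tx)\,dx$, which tends to $0$ by (\ref{osc}) and dominated convergence. To the other terms we apply the ergodic theorem. This gives, almost surely,
$$\limsup_{T\to\infty}|v(Te)-\mu_s|\le C\,\E\Big[\int_s^\infty(\D v+q\beta)(te)\frac{dt}t+\int_{s/C}^{Cs}q(te)\frac{dt}t\ \Big|\ \mathcal I_e\Big].$$
By (\ref{mean}), the expectation of the right-hand side tends to $0$ as $s\to\infty$. Thus $\limsup v(Te)=\liminf v(Te)$ almost surely. The limit is also the $L^1$ limit of $\mu_s$, hence it is $\mathcal I_e$-measurable. The convergence is locally uniform by (\ref{osc}).\sn

\noindent{\bf Proof of Lemma~\ref{carleson}.} An \emph{adjoint solution} is a solution $m$ of $\partial_{ij}(A_{ij}m)=0$. Since $A$ is Lipschitz, this is a divergence form equation with bounded coefficients, and its solutions are continuous and in $H^1_{\rm loc}$. We fix a positive adjoint solution $m$ in $\R^N$, for instance a normalized limit of Green functions whose poles tend to infinity, and we write $m(E):=\int_Em$.

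We need two results of Bauman \cite{B} and of Fabes and Stroock \cite{FS} (see also \cite{Es}). Their constants depend only on the dimension and the ellipticity.

\smallskip
(A1) The measure $m$ is doubling and satisfies a reverse H\"older inequality on balls. Hence, by \cite{CF}, $|E|/|Q|\le C(m(E)/m(Q))^c$ for every cube $Q$ and $E\subset Q$.

\smallskip
(A2) If $m_1\ge0$ and $m_2>0$ are adjoint solutions in $B_{4r}$, then $\sup_{B_r}m_1/m_2\le C\inf_{B_r}m_1/m_2$. Hence $m_1/m_2$ satisfies a scale invariant interior H\"older estimate.

\smallskip
For completeness, here is the reason. Let $0\le f\in C_c^\infty(B_1)$ and let $-L\phi=f$ in $B_3$, $\phi=0$ on $\partial B_3$. By the Harnack inequality on $\partial B_2$ and radial barriers, $|D\phi|$ is comparable to $\phi(2e_1)$ everywhere on $\partial B_3$. By Green's formula, $\int m_if$ is then comparable to $\phi(2e_1)\int_{\partial B_3}m_i$, which gives (A2). Moreover $\phi(2e_1)\le C\|f\|_{L^N}$ by the ABP estimate, and $\phi(2e_1)\ge c$ if $f=1$ on $B_{1/4}$. This gives (A1).

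We fix $\gamma\in(0,\alpha]$ small enough for the H\"older estimate used in Step 2.

\smallskip
\noindent{\bf Step 1: weighted averages of $A$.} Let $\eta_{x,r}(y):=(1-|y-x|/r)^+$ and
$$A_{x,r}:=\frac{\int\eta_{x,r}A\,m}{\int\eta_{x,r}\,m}\in\A,\qquad
\vartheta(x,r):=\sup_\phi\frac{\big\|\int\phi\,(A-A_{x,r})\,m\big\|}{m(B_r(x))}.$$
The supremum is over the functions $\phi$ which vanish outside $B_r(x)$ and satisfy $[\phi]_{C^\gamma}\le r^{-\gamma}$, as in Wilson's intrinsic square function \cite{W}. By doubling,
\begin{equation}\label{nest}
\|A_{y,s}-A_{x,r}\|+\vartheta(y,s)\le C_{r/s}\,\vartheta(x,r)\quad\hbox{if }B_s(y)\subset B_r(x),
\end{equation}
where $C_{r/s}$ stays bounded when $r/s$ does. We claim that
\begin{equation}\label{theta}
\int_0^R\int_{B_R}\vartheta(x,r)^2\,dx\,\frac{dr}r\le CR^N .
\end{equation}

For a dyadic cube $Q$ of center $x_Q$ and side $\ell_Q$, put $\vartheta_Q:=\vartheta(x_Q,N\ell_Q)$. Subtracting a multiple of $\eta_{x_Q,N\ell_Q}$ from an almost optimal $\phi$, we find $\phi_Q$, vanishing outside $B_{N\ell_Q}(x_Q)$, with
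$$[\phi_Q]_{C^\gamma}\le C\ell_Q^{-\gamma},\qquad\int\phi_Q\,m=0,\qquad\Big\|\int\phi_QA\,m\Big\|\ge c\,\vartheta_Q\,m(Q).$$
If $\ell_{Q'}\le\ell_Q$, then $|\int\phi_Q\phi_{Q'}m|\le C(\ell_{Q'}/\ell_Q)^\gamma m(Q')$, and this integral vanishes unless $Q'\subset CQ$. By Schur's test with the weights $m(Q)^{1/2}$, the Gram matrix of the family $m(Q)^{-1/2}\phi_Q$ in $L^2(m)$ is bounded on $\ell^2$. So this family satisfies Bessel's inequality, and for every dyadic $Q_0$,
\begin{equation}\label{bessel}
\sum_{Q\subset Q_0}\vartheta_Q^2\,m(Q)\le C\int_{CQ_0}\|A\|^2m\le C\,m(Q_0).
\end{equation}

To pass to Lebesgue measure, we replace all but finitely many $\vartheta_Q$ by $0$. Then $\Sigma:=\sup_{Q_0}|Q_0|^{-1}\sum_{Q\subset Q_0}\vartheta_Q^2|Q|$ is finite. Given $Q_0$ and $h>0$, let $Q_j\subset Q_0$ be the maximal dyadic cubes such that $\sum_{Q_j\subset Q\subset Q_0}\vartheta_Q^2>h$. By (\ref{bessel}), $m(\bigcup Q_j)\le Cm(Q_0)/h$. By (A1), $|\bigcup Q_j|\le|Q_0|/2$ for a suitable $h=h(N,\lambda,\Lambda)$. The cubes contained in no $Q_j$ contribute at most $h|Q_0|$ to $\sum\vartheta_Q^2|Q|$. Hence $\Sigma\le h+\Sigma/2$, that is $\Sigma\le2h$. Removing the truncation and using (\ref{nest}), we get (\ref{theta}).

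\smallskip
\noindent{\bf Step 2: an estimate which is linear in $\vartheta$.} We show that, for $a\in\A$,
\begin{equation}\label{local}
\|\pi_{0,1}-\pi[a]\|_*\le C\|A_{0,1}-a\|+C\int_0^4\Big(\vartheta(0,s)+\int_B\vartheta(y,s)\,dy\Big)ds .
\end{equation}
Let $\|w\|_{C^\alpha(\bar B)}\le1$ and let $u$, with $|u|\le1$, solve $Vu-\tr(aD^2u)=Vw$ in $B$. By Schauder's estimates, $|D^2u|+d(z)^\gamma[D^2u]_{C^\gamma}\le Cd(z)^{-2}$ in $B_{d(z)/8}(z)$. We apply (\ref{rep}) for $a$ and for $A$. If $\G$ is the Green function associated with $A$, this gives
\begin{equation}\label{diff}
\pi_{0,1}(w)-\pi[a](w)=\int_B\G\,\tr\big((A-a)D^2u\big).
\end{equation}

We cover $B\setminus\{0\}$ by Whitney balls $W_i=B_{\rho_i}(z_i)$ with bounded overlap, where $\rho_i=c_0\min(|z_i|,1-|z_i|)$. Let $(\xi_i)$ be a subordinate partition of unity with $|D\xi_i|\le C/\rho_i$. We take $c_0$ so small that $16\rho_iV(z_i)^{1/2}\le1$, that $B_{16\rho_i}(z_i)\subset B\setminus\{0\}$, and that $1/2\le V/V(z_i)\le2$ in this ball.

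Away from $0$, $L^*\G=V\G$. Therefore $\G(z)\cos(V(z_i)^{1/2}s)$ and $m(z)$ are nonnegative adjoint solutions for the uniformly elliptic operator
$$L+\frac{V(z)}{V(z_i)}\,\partial_s^2$$
in the ball of $\R^{N+1}$ of center $(z_i,0)$ and radius $16\rho_i$. By (A2), the matrix valued function $\Psi_i:=\xi_i\,(\G/m)\,D^2u$ satisfies
$$\|\Psi_i\|_\infty+\rho_i^\gamma[\Psi_i]_{C^\gamma}\le\frac{C\sigma_i}{m(W_i)},\qquad\hbox{where }\sigma_i:=d(z_i)^{-2}\int_{W_i}\G .$$
The right-hand side of (\ref{diff}) equals $\sum_i\int\tr((A-a)\Psi_i)\,m$, and so it is bounded by
$$C\sum_i\sigma_i\big(\vartheta(z_i,\rho_i)+\|A_{z_i,\rho_i}-A_{0,1}\|+\|A_{0,1}-a\|\big).$$
Since $\sum\sigma_i\le C$, the last term gives the first term of (\ref{local}). Next, if $|y-z_i|\le\rho_i/c_0$, we apply (\ref{nest}) along balls of center $y$ and dyadic radii, and obtain
$$\vartheta(z_i,\rho_i)+\|A_{z_i,\rho_i}-A_{0,1}\|\le C\int_{\rho_i}^4\vartheta(y,s)\,\frac{ds}s .$$

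If $|z_i|\le1/2$, we take $y=0$. By (\ref{green}), the sum of the $\sigma_i$ over such balls with $\rho_i\le s$ is at most $Cs$. These balls thus contribute at most $C\int_0^4\vartheta(0,s)\,ds$.

If $|z_i|>1/2$, then $\sigma_i\le C\rho_i^{N+1}$ by (\ref{green}). Averaging over $y\in W_i$, we bound the contribution of $W_i$ by $C\int_0^4\int_{W_i}\vartheta(y,s)\,dy\,ds$. This proves (\ref{local}).

\smallskip
\noindent{\bf Step 3: conclusion.} We rescale (\ref{local}) to each ball $B_s(y)$ in the definition of $b(x,r)$, with $a=A_{x,r}$. By (\ref{nest}), $\|A_{y,s}-a\|\le C\int_{2\Gamma}^{4\Gamma}\vartheta(y,\sigma r)\,d\sigma$. Hence
$$b(x,r)\le C\int_0^{4\Gamma}\avg_{y\in B_{2\Gamma r}(x)}\vartheta(y,\sigma r)\,d\sigma .$$
The lemma follows from the Cauchy--Schwarz inequality, Fubini's theorem and (\ref{theta}).\sn

\noindent{\bf Proof of Lemma~\ref{flux}.} Note that $\beta\le2$, that $p,q\le C$, and that $|\zeta(y)-\zeta(x)|\le C\zeta^*(x)$ for $y\in H_{30}(x)$. We set $\mathcal R:=\int q(\zeta\beta+\zeta^*)\,dx/t$.

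\smallskip
\noindent{\bf Step 1: freezing the measures.} Let $(x_i)$ be a maximal family of points of $P$ at mutual hyperbolic distances at least $1$. Let $\chi_i\ge0$ be a partition of unity with $\operatorname{supp}\chi_i\subset H_2(x_i)$ and $t|D\chi_i|+t^2|D^2\chi_i|\le C$. We choose $\nu_i\in\mathcal K$ minimizing $\avg_{y\in H_{10}(x_i)}\|\nu_y-\nu_i\|_*$. This minimum is at most $C\beta(y)$ for every $y\in H_{10}(x_i)$.

Since $\log(1+z_N)\le z_N-z_N^2/4$ on $\bar B_{1/2}$ and $\nu_i\in\mathcal K$,
$$k_i:=-\Big(\int\log(1+z_N)\,\nu_i(dz)\Big)^{-1}\in[1/C,C].$$
Comparing $\nu_i$ and $\nu_j$ with $\nu_x$ for $x\in H_1(y)$, we get
\begin{equation}\label{close}
\|k_i\nu_i-k_j\nu_j\|_*\le C\beta(y)\quad\hbox{if }x_i,x_j\in H_4(y).
\end{equation}
We define $k:=\sum k_i\chi_i$ and
$$\tilde\D f(x):=\sum_ik_i\chi_i(x)\int\big(f(x+tz)-f(x)\big)\,\nu_i(dz).$$
For $x\in H_2(x_i)$ and $y\in H_1(x_i)$, the $C^\alpha$ norm of $z\mapsto w(x+tz)-w(x)$ on $\bar B_{1/2}$ is at most $Cq(y)$. We multiply by $\zeta(x)\chi_i(x)\|\nu_x-\nu_i\|_*$, integrate in $x$, average in $y$ and sum over $i$. This gives
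\begin{equation}\label{freeze}
\int\zeta\,|\tilde\D w-k\,\D w|\,\frac{dx}t\le C\mathcal R .
\end{equation}

\noindent{\bf Step 2: an identity in divergence form.} We claim that there is a vector field $Z\in C^1_c(P)$ such that, for every continuous $f$,
\begin{equation}\label{ident}
\int\zeta\,\tilde\D f\,\frac{dx}t=\int f\,(\partial_t\zeta-\dv Z)\,dx,\qquad|Z|+t|DZ|\le C(\zeta\beta+\zeta^*).
\end{equation}
It is enough to consider smooth $f$. We write $f(x+tz)-f(x)=t\int_0^1z\cdot Df(x+stz)\,ds$. The change of variables $y=x+stz$ has Jacobian $1+sz_N$. So the left-hand side of (\ref{ident}) is $\int U\cdot Df\,dy$, with
$$U(y):=\sum_ik_i\iint_0^1(\zeta\chi_i)\Big(y-\frac{sy_Nz}{1+sz_N}\Big)\frac{z}{1+sz_N}\,ds\,\nu_i(dz).$$
Let
$$X_i:=k_i\iint_0^1\frac z{1+sz_N}\,ds\,\nu_i(dz),\qquad X:=\sum_i\chi_iX_i .$$
By the choice of $k_i$, the last component of $X$ is $-1$.

Given $y$, pick $j$ with $y\in H_1(x_j)$. By (\ref{close}), $|X-X_j|+t|DX|+t^2|D^2X|\le C\beta$ at $y$. The integrands which define $U(y)$ and $y_NDU(y)$ vanish unless $x_i\in H_4(y)$, and their Lipschitz norms in $z$ are at most $C(\zeta+\zeta^*)(y)$. So replacing every $k_i\nu_i$ by $k_j\nu_j$ changes these two quantities by at most $C\beta(\zeta+\zeta^*)$. Then we use $\sum\chi_i=1$ and replace the argument of $\zeta$ by $y$, at the cost $C\zeta^*$. Thus
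$$|U-\zeta X|+t|D(U-\zeta X)|\le C(\zeta\beta+\zeta^*).$$

It remains to treat $\int\zeta X\cdot Df$. The last component gives $-\int\zeta\,\partial_tf=\int f\,\partial_t\zeta$. For $l<N$ and $h:=\zeta X\cdot e_l$, we integrate by parts as in \cite{KP}:
$$\int h\,\partial_lf=\int t\,(\partial_lh\,\partial_tf-\partial_th\,\partial_lf).$$
Since $t|Dh|+t^2|D^2h|\le C(\zeta\beta+\zeta^*)$, the claim is proved.

\smallskip
\noindent{\bf Step 3: conclusion.} For $f=w$ or $f=w^2$,
$$\Big|\int f\dv Z\Big|=\Big|\sum_i\int(f-f(x_i))\dv(\chi_iZ)\Big|\le C\mathcal R .$$
With $f=w$, (\ref{ident}) and (\ref{freeze}) give (\ref{fb}). Next, $\nu_i\ge\kappa\,dz$ on $B_\kappa$, $0\le w\le1$ and $\D w\ge0$, so
$$\tilde\D(w^2)\ge c\,p^2+2w\,\tilde\D w\ge c\,p^2-2|\tilde\D w-k\,\D w| .$$
Hence (\ref{ident}) with $f=w^2$ gives $\int\zeta p^2dx/t\le C\mathcal R+C\int\zeta^*dx/t$. By (\ref{hyp}) and Fubini's theorem,
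$$\int\zeta q^2\,\frac{dx}t\le C\int(\zeta+\zeta^*)\,p^2\,\frac{dx}t\le C\int\zeta q\beta\,\frac{dx}t+C\int\zeta^*\frac{dx}t .$$
Young's inequality yields (\ref{fa}).\sn

\section{Application to homogenization in half-spaces and polytopes}\label{s-flat}

We come back to (\ref{hom}), with the following assumptions.

\medskip
\noindent(F4)\quad $\tilde F$ is convex in $M$ and satisfies (F0)--(F2). Moreover $|\tilde F-F|\le K$ for some $F$ satisfying (F0)--(F3).

\medskip
\noindent(F5)\quad The action is ergodic. The function $g(y,x,\omega)$ is bounded, stationary in $y$, and uniformly continuous in $(y,x)$, uniformly in $\omega$.

\medskip
By \cite{CSW}, there is a deterministic, uniformly elliptic $\overline F$ with the following property. Almost surely, every locally uniform limit of solutions of the equation in (\ref{hom}), along a sequence $\e\to0$, solves $\overline F(D^2u)=0$. If the inward normal $n(x)$ at $x\in\partial\OO$ is an ergodic direction, we set
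$$\gb(x):=\mu\big(g(\cdot,x,\cdot),F,n(x)\big).$$
The expected limit problem is
\begin{equation}\label{lim}
\overline F(D^2u)=0\quad\hbox{in }\OO,\qquad u=\gb\quad\hbox{on }\partial\OO .
\end{equation}

\begin{thm}\label{flat}
Assume (F4)--(F5).

\noindent{\bf (i)} Let $\OO=P$ with $e$ ergodic, and let $\ue$ be uniformly bounded solutions of (\ref{hom}); they exist for instance if $\tilde F=F$. Then, almost surely, $\ue$ converges locally uniformly in $P$ to the unique bounded solution of (\ref{lim}).

\noindent{\bf (ii)} Let $\OO$ be a bounded convex polytope whose faces have ergodic normals. Then $\ue$ converges in probability, locally uniformly in $\OO$, to the unique bounded solution of (\ref{lim}), the boundary condition being imposed on the open $(N-1)$-dimensional faces.
\end{thm}

\noindent{\bf Proof.} For $x_0$ in an open face, let $v_{x_0}$ solve (\ref{cell}) with $e=n(x_0)$ and $\psi=g(\cdot,x_0,\cdot)$. We put $v^\e_{x_0}(x):=v_{x_0}(\e^{-1}(x-x_0),\tau_{x_0/\e}\,\omega)$.

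\begin{lemma}\label{near}
There is a modulus $\varpi$, independent of $\e$ and $\omega$ and locally uniform in $x_0$, such that $|\ue-v^\e_{x_0}|(x)\le\varpi(|x-x_0|)$ in $\OO$.
\end{lemma}

Let $x_0$ run through a countable dense subset of the open faces. In case (i), $v^\e_{x_0}(x)=v_{x_0}(x/\e,\omega)$, which converges almost surely to $\gb(x_0)$, locally uniformly, by Theorem~\ref{tail}. In case (ii), this convergence holds in probability, because $\tau_{x_0/\e}$ preserves the measure. So any sequence $\e\to0$ has a subsequence along which it holds almost surely for all these $x_0$.

The functions $\ue$ are uniformly bounded and locally equicontinuous. Any of their limits $u$ solves $\overline F(D^2u)=0$ and satisfies $|u(x)-\gb(x_0)|\le\varpi(|x-x_0|)$. By comparison, $\gb$ is continuous on each face. Hence $u$ takes the value $\gb$ continuously on the open faces.

It remains to prove uniqueness. The difference $W$ of two bounded solutions is in $\mathcal S$ and vanishes on the open faces. In case (i), we have already seen that $W=0$. In case (ii), suppose that $S:=\sup W>0$. Let $x\in\OO$, let $x_0$ be a nearest boundary point, and put $r:=|x-x_0|$. Distinct faces have distinct normals, so $x_0$ lies in one open face, at distance at least $cr$ from the others. Here and below the constants may depend on $\OO$. A barrier in the half-ball $B_{cr}(x_0)\cap\OO$ gives $W(x_0+c'r\,n(x_0))\le S/2$. By the Harnack inequality for $S-W$ in $B_r(x)$, $W(x)\le(1-c'')S$. Since $x$ is arbitrary, this is a contradiction. The same argument applies to $-W$.\sn

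\noindent{\bf Proof of Lemma~\ref{near}.} By homogeneity and stationarity, $F(D^2v^\e_{x_0},x/\e,\omega)=0$. By (F4), the uniformly bounded function $W:=\ue-v^\e_{x_0}$ satisfies $\mathcal M^-(D^2W)\le K$ and $\mathcal M^+(D^2W)\ge-K$. On the face which contains $x_0$, it equals $g(x/\e,x,\omega)-g(x/\e,x_0,\omega)$. This is bounded by the modulus of continuity of $g$ at $|x-x_0|$. The usual barrier at $x_0$ concludes the proof.\sn

\section{Examples and Remarks}\label{s-ex}

The model for (F4) is the Bellman operator
$$\tilde F(M,y,\omega)=\sup_{j\in\mathbb N}\big\{-\tr(A_j(y,\omega)M)-f_j(y,\omega)\big\},$$
where $A_j\in\A$ and $f_j$ are stationary, uniformly bounded and uniformly Lipschitz in $y$. Then $F$ is obtained by dropping the $f_j$.

The condition on the normals is mild. If the action is mixing, every direction is ergodic. If it is only ergodic and $e'\ne\pm e$, the conditional expectations on $\mathcal I_e$ and $\mathcal I_{e'}$ commute, and their product is $\E$. The spaces of $\mathcal I_e$-measurable functions of mean zero are therefore pairwise orthogonal in the separable space $L^2(\Omega)$. So only countably many directions are not ergodic, as in \cite{PS}. In a periodic medium with a uniform random shift, these are the rational directions.

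It is natural to ask whether Theorem~\ref{flat} extends to a smooth, uniformly convex domain, where $\gb$ is defined outside a countable set. It does not.

\begin{thm}\label{counter}
Let $\OO$ be the unit disc of $\R^2$ and $\tilde F(M)=F(M)=\max\{-\tr(aM):\ I\le a\le2I\}$. There are an ergodic action and a bounded, stationary function $g(y,\omega)$, $1$-Lipschitz in $y$, such that $\E\,\ue(0)$ has no limit as $\e\to0$.
\end{thm}

Changing $u$ into $-u$, we work with the equation $\max_{I\le a\le2I}\tr(aD^2u)=0$, whose solutions are superharmonic. For a continuous function $f(\theta)$ on the circle, let $\U f$ be the value at $0$ of the solution with datum $f$. For an almost periodic $\psi$ on $\R$, the bounded solution in the upper half-plane with datum $\psi$ converges to a constant $\mu(\psi)$ as the height tends to infinity, uniformly in the horizontal variable \cite[Theorem 2.2]{BM}. Both $\U$ and $\mu$ are monotone and sublinear, and commute with the addition of constants. Moreover $\U f$ is at least the mean of $f$, and $\mu$ is invariant under invertible affine changes of the variable.

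We need two more facts. First, $\mu_0:=\mu(\cos)>0$. Indeed the horizontal mean of the solution is concave, bounded, and zero on the boundary. If $\mu_0\le0$, it vanishes identically. Then the solution is harmonic, and the equation forces $D^2u=0$, which is absurd.

Second, consider a datum with values in $[0,1]$, supported in an arc of length $\ell$, or in one interval of length $\ell$ per period $2\pi$. By a barrier and the Harnack inequality, the supremum of the solution at distance at least $r$ from the support drops by a fixed factor when $r$ doubles, for $\ell\le r\le1/4$. So the solution is $O(\ell^{c})$ at any fixed distance from the boundary. Summing such solutions, one sees that a bounded function of $\mathcal S$ in the disc is zero if it tends to $0$ at all but countably many boundary points (cf.\ \cite{F}).

\begin{lemma}\label{two}
{\bf (i)} Let $f_n,\tilde f_n$ be uniformly bounded continuous functions on the circle, and let $r_n\to0^+$. Assume that, for each $\theta$ outside a countable set, there is a set $\mathcal C_\theta$ of almost periodic functions, compact for the uniform norm, with the following property. If $\theta_n\to\theta$, every subsequence has a further subsequence along which, locally uniformly,
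$$f_n(\theta_n+r_n\,\cdot)\to\psi\in\mathcal C_\theta\qquad\hbox{and}\qquad\tilde f_n(\theta_n+r_n\,\cdot)\to\mu(\psi).$$
Then $\U f_n-\U\tilde f_n\to0$.

\noindent{\bf (ii)} If $\Psi$ is almost periodic on $\R^2$, then
$$\mu\big(s\mapsto\Psi(\delta s,s)\big)\longrightarrow\mu\big(r\mapsto\mu(\Psi(r,\cdot))\big)\quad\hbox{as }0\ne\delta\to0 .$$
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{counter}.} We write $x_\theta:=(\cos\theta,\sin\theta)$. We consider continuous functions $G(y,\theta)$ with values in $[0,1]$, which are $2\pi\mathbb Z^2$-periodic in $y$ and $\pi$-periodic in $\theta$. For $R>0$ and $z\in\R^2$, we set
$$\U_{R,z}G:=\U\big(\theta\mapsto G(z+Rx_\theta,\theta)\big).$$
The idea is that data depending on $y$ alone can imitate any such dependence on the normal.

\smallskip
\noindent{\bf Step 1: a tail which depends on the direction.} Let $\psi_0(y):=(2+\cos y_1+\cos y_2)/4$. Following the second cell problem of \cite{FK}, we set, for $\xi\ne0$,
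$$\Phi(\xi):=\mu\big(r\mapsto\mu(s\mapsto\psi_0(r\xi^\perp+s\xi))\big)\in[0,1].$$
It depends only on the line $\R\xi$. By Lemma~\ref{two}(ii), it is the limit of $\mu(s\mapsto\psi_0(s\xi'))$ when the line $\R\xi'\ne\R\xi$ tends to $\R\xi$. Hence $\Phi$ is continuous. If $\xi$ has irrational slope, Kronecker's theorem shows that $\mu(s\mapsto\psi_0(z+s\xi))$ is independent of $z$, and so it equals $\Phi(\xi)$.

For $\xi=(1,0)$, we find $4\Phi-2=2\mu_0$. For $\xi=(1,1)$, we use $\cos(s-r)+\cos(s+r)=2\cos r\cos s$ and find $4\Phi-2=2\mu_0\,\mu(|\cos|)$. This is smaller, by the strong maximum principle.

For an integer matrix $T$ with $\det T\ne0$, put $\Phi_T(\theta):=\Phi(Tx_\theta^\perp)$. If $\theta\ne\theta'$ modulo $\pi$, some $T$ sends the lines spanned by $x_\theta^\perp$ and $x_{\theta'}^\perp$ arbitrarily close to those spanned by $(1,0)$ and $(1,1)$. For this $T$, $\Phi_T(\theta)>\Phi_T(\theta')$.

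\smallskip
\noindent{\bf Step 2: removing the dependence on $\theta$.} Given $G$ and $R_0,\eta>0$, we claim that there is a periodic Lipschitz function $g:\R^2\to[0,1]$ such that
\begin{equation}\label{imit}
|\U_{R,z}\,g-\U_{R,z}G|\le\eta\quad\hbox{for all }R\ge R_0,\ z\in\R^2 .
\end{equation}

Consider the functions $\Pi(y,\Phi_{T_1}(\theta),\dots,\Phi_{T_l}(\theta))$, where $l$ and the $T_j$ are arbitrary, and $\Pi$ is continuous, periodic in $y$ and nondecreasing in its other variables. They form a lattice which, by Step 1, interpolates arbitrary values at any two distinct points $(y,\theta)$. By the lattice form of the Stone--Weierstrass theorem, we may assume that $G$ has this form, with $0\le\Pi\le1$.

We may also assume that $\Pi$ is affine in each of its last variables, if the $T_j$ are allowed to repeat. For this we use Bernstein's approximation: we replace each argument $\Phi_{T_j}$ by the mean of many independent Bernoulli variables of parameter $\Phi_{T_j}$, and take the expectation. The result is affine and nondecreasing in each of the parameters, and has values in $[0,1]$.

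We now remove these variables one at a time. With respect to one of them, the function reads $G_0+G_1\Phi_T(\theta)$, with $G_0(y,\theta)$ and $G_1(y,\theta)\ge0$ continuous and periodic. We replace it by $G_0+G_1\psi_0(nTy)$. For arbitrary $R_n\ge R_0$ and $z_n$, we apply Lemma~\ref{two}(i) to the two resulting boundary data, with $r_n=1/(nR_n)$. If $x_\theta$ has irrational slope, the blow-up limits have the form $a_0+a_1\psi_0(z+sTx_\theta^\perp)$ and $a_0+a_1\Phi_T(\theta)$ with $a_1\ge0$, as required. So the replacement changes $\U_{R,z}$ by $o(1)$ as $n\to\infty$, uniformly in $R\ge R_0$ and $z$. The new function has the same structure with one variable fewer. After finitely many steps and a mollification, we obtain (\ref{imit}).

\smallskip
\noindent{\bf Step 3: data seen by one circle and not by the larger ones.} For each $\eta>0$, we construct a periodic Lipschitz $g:\R^2\to[0,1]$ and $R_0>0$ such that
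\begin{equation}\label{block}
\inf_z\U_{R_0,z}\,g\ge1-3\eta,\qquad\limsup_{R\to\infty}\ \sup_z\U_{R,z}\,g\le2\eta .
\end{equation}

Cut $\R/2\pi\mathbb Z$ into $l$ equal intervals. Let $\chi_i$ be continuous, with values in $[0,1]$, equal to $1$ on the $i$-th interval and supported in its triple. We fix $l$ so large that $\mu(\chi_i)\le\eta$.

Choose distinct $p_1,\dots,p_l\in[-\mu_0,\mu_0]$. Since $\mu(\pm(\cos-p_i))\ge0$, we have $\mu(-(a+\cos-p_i)^2)\ge-a^2-4$ for every real $a$. By Lemma~\ref{two}(i), we can therefore choose integers $n_1,n_2,\dots$ successively such that
$$\U\Big(-\Big(\sum_{j\le J}(\cos2n_j\theta-p_i)\Big)^2\Big)\ge-5J\quad\hbox{for all }i\hbox{ and }J.$$
This is the mechanism of Peng's law of large numbers \cite{P}. Let $S:=J^{-1}\sum_{j\le J}\cos2n_j\theta$ and $\phi_i:=(1-(S-p_i)^2/\rho^2)^+$, where $0<2\rho<\min_{i\ne j}|p_i-p_j|$. The functions $\phi_i$ have disjoint supports, and $\U\phi_i\ge1-5/(J\rho^2)\ge1-\eta$ for large $J$. We set
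$$G(y,\theta):=\sum_i\chi_i(y_1)\,\phi_i(\theta).$$

For each $z$, $G(z,\cdot)$ dominates one of the $\phi_i$. So $\U_{R_0,z}G\ge1-2\eta$ for all $z$, if $R_0$ is small. On the other hand, for each $\theta$, $G(\cdot,\theta)$ is a function of $y_1$ which is dominated by one of the $\chi_i$. Given $R_n\to\infty$ and $z_n$, we apply Lemma~\ref{two}(i) with $r_n=1/R_n$ and $\tilde f_n(\theta)=\mu(G(\cdot,\theta))\le\eta$. The exceptional angles are those with $\sin\theta=0$. This gives $\limsup\U_{R_n,z_n}G\le\eta$. Now (\ref{block}) follows from (\ref{imit}).

\smallskip
\noindent{\bf Step 4: the random field.} The function $g$ in (\ref{block}) has mean at most $2\eta$, since $\U$ dominates the mean on the circle. Dilating such functions by large factors, we choose inductively $\eta_j\le2^{-j-2}$, $1$-Lipschitz functions $g_j:\R^2\to[0,1]$ with period lattice $\ell_j\mathbb Z^2$ and mean at most $\eta_j$, and radii $R'_j>R_j>R'_{j-1}+1$, such that
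$$\inf_z\U_{R_j,z}\,g_j\ge1-\eta_j,\qquad\sup_z\U_{R'_j,z}\,g_i\le\eta_i\quad\hbox{for }1\le i\le j .$$
We can arrange that the numbers $1/\ell_j$ are rationally independent. A $1$-Lipschitz function $f$ with values in $[0,1]$ satisfies $\sup_{B_R}f\le C(\int_{B_{R+1}}f)^{1/3}$. So we can also take $\eta_j$ so small that the mean over $z$ of $\sup_{B_{R'_{j-1}}(z)}g_j$ is at most $2^{-j-2}$.

Let $\Omega:=\prod_j\R^2/\ell_j\mathbb Z^2$, with Haar measure and the diagonal action of $\R^2$. By rational independence, this action is ergodic. We put $g(y,\omega):=\sup_jg_j(y+\omega_j)$. If $\e=1/R_j$, then $\ue(0)\ge7/8$ by monotonicity. If $\e=1/R'_j$, sublinearity gives
$$\E\,\ue(0)\le\sum_{i\le j}\eta_i+\sum_{i>j}\E\sup_{B_{R'_j}(\omega_i)}g_i\le\frac14 .$$
The theorem is proved.\sn

\noindent{\bf Proof of Lemma~\ref{two}.} (i) Let $W_n\in\mathcal S$ be the difference of the two solutions. Fix a non-exceptional $\theta$ and $\eta>0$. By compactness, there is a height $h$ at which the half-plane solution with datum $\psi$ is within $\eta$ of $\mu(\psi)$, for all $\psi\in\mathcal C_\theta$. We blow up at $x_{\theta_n}$ at scale $r_n$. Barriers and uniqueness in the half-plane give
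$$\limsup_n|W_n((1-hr_n)x_{\theta_n})|\le\eta\quad\hbox{whenever }\theta_n\to\theta .$$
Hence $|W_n((1-hr_n)x_{\theta'})|\le2\eta$ for all large $n$ and all $\theta'$ in a fixed neighborhood of $\theta$. By a barrier in the disc of radius $1-hr_n$, any locally uniform limit $W$ of $W_n$ satisfies $\limsup_{x\to x_\theta}|W|\le2\eta$. Thus $W$ tends to $0$ at all but countably many boundary points, and $W=0$.

(ii) The family $\{\Psi(r,s+\cdot)\}_{r,s}$ is precompact, and we choose $h$ for it as above. We compare the solutions with data $\Psi(\delta s,s)$ and $\mu(\Psi(\delta s,\cdot))$. The same compactness argument, with horizontal translations, shows that they differ by at most $2\eta$ on the line of height $h$ when $\delta$ is small. By comparison, their limits at infinity differ by at most $2\eta$.\sn

\section{The linear case: problems in smooth domains}

For linear equations, the obstruction of Theorem~\ref{counter} disappears. In this section $\tilde F=F=-\tr(A(y,\omega)M)$, where $A\in\A$ is stationary and uniformly Lipschitz in $y$. Then $\overline F(M)=-\tr(\overline AM)$ for a constant matrix $\overline A$.

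\begin{thm}\label{smooth}
Assume (F5). Let $\OO$ be a bounded $C^2$ domain such that $n(x)$ is ergodic for almost every $x\in\partial\OO$. Then $\ue$ converges in probability, locally uniformly in $\OO$, to the solution of (\ref{lim}) given by the Poisson integral of $\gb\in L^\infty(\partial\OO)$.
\end{thm}

By Section~\ref{s-ex}, the condition on $\OO$ holds for every strictly convex domain and for almost every rotation of any domain. If the action is mixing, it always holds.

\medskip
\noindent{\bf Proof.} {\bf Step 1: blow-up.} Let $x_0\in\partial\OO$ have an ergodic normal. By stationarity, $\ue(x_0+\e\,\cdot)$ has the law of the solution of $Lv=0$ in $\e^{-1}(\OO-x_0)$ with datum $g(y,x_0+\e y,\omega)$. For each $\omega$, barriers and uniqueness show that this solution converges locally uniformly to the solution $v_{x_0}$ of (\ref{cell}) with $e=n(x_0)$ and $\psi=g(\cdot,x_0,\cdot)$. By Theorem~\ref{tail}, if $\xi\cdot n(x_0)>0$,
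\begin{equation}\label{blow}
\lim_{R\to\infty}\ \lim_{\e\to0}\ \E\,|\ue(x_0+\e R\xi)-\gb(x_0)|=0 .
\end{equation}
In particular $\gb$ is measurable.

\smallskip
\noindent{\bf Step 2: crossing the intermediate scales.} We may assume that $0\le g\le1$. Near a boundary point, in suitable orthonormal coordinates, $\OO=\{x_N>h(x')\}$ with $h\in C^2$ and $|Dh|\le1$. We set $\Theta(x',t):=(x',h(x')+t)$ and $w:=\ue\circ\Theta$, for $x'$ in a small ball and small $t>0$. Constants may now depend on $\OO$ and on the cut-off functions in $x'$, but not on $\e$.

Let $\nu_y$ be the image of $\pi_{\Theta(y)/\e,\,y_N/(4\e)}$ under the map
$$z\longmapsto y_N^{-1}\Big(\Theta^{-1}\big(\Theta(y)+y_Nz/4\big)-y\Big).$$
This map is $\frac12$-Lipschitz and sends $\bar B$ into $\bar B_{1/2}$. Since $\ue(\e\,\cdot)$ solves $Lu=0$, we have $\D w=0$. The second part of (\ref{hyp}) holds as before, because $\Theta$ is bi-Lipschitz.

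For $y\in H_{20}(x)$, the above map is within $Ct$ of the linear map $z\mapsto D\Theta(x)^{-1}z/4$. If $\kappa$ is small, the latter sends $\pi[a]$ into $\mathcal K$ for every $a\in\A$. Hence
\begin{equation}\label{betac}
\beta(x)\le Cb(\Theta(x)/\e,t/\e)+Ct^\alpha,\qquad\E\,\beta(x)^2\le C\,\E\,b(0,t/\e)^2+Ct^{2\alpha}.
\end{equation}
We use (\ref{fa}) with $\zeta=\varphi_0(x')(\chi(t/s)-\chi(t/t_0))$, where $t_0$ is small and $\varphi_0=1$ on a ball $B'\subset\R^{N-1}$. Letting $s\to0$ and using (\ref{Eb}), we get
\begin{equation}\label{qc}
\E\int_{B'\times(0,t_0)}q^2\,\frac{dx}t\le C .
\end{equation}

Now let $0\le\varphi\in C_c^\infty(B')$, let $j$ be large and $\e<\exp(-4j)$. We take
$$\zeta(x):=\varphi(x')\,\chi\Big(\frac1j\log\frac t\e\Big)\,\chi\Big(\frac1j\log\frac1t\Big).$$
Then $\int(\zeta^*)^2dx/t\le C/j$, and
$$\int w\,\partial_t\zeta=\iint_1^2\varphi(x')\chi'(\sigma)\Big[w\big(x',\e\exp(j\sigma)\big)-w\big(x',\exp(-j\sigma)\big)\Big]d\sigma\,dx' .$$
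By (\ref{fb}), (\ref{betac}), (\ref{qc}) and the Cauchy--Schwarz inequality,
$$\E\,\Big|\int w\,\partial_t\zeta\Big|\le C\Big(\frac1j+\int_{\exp(j)}^\infty\E\,b(0,r)^2\,\frac{dr}r\Big)^{1/2}.$$
By (\ref{Eb}), this tends to $0$ as $j\to\infty$, uniformly in $\e$. With (\ref{blow}) and dominated convergence, we deduce that
\begin{equation}\label{trace}
\lim_{j\to\infty}\ \limsup_{\e\to0}\ \E\,\Big|J_j(\ue)-\int\varphi(x')\,\gb(\Theta(x',0))\,dx'\Big|=0,
\end{equation}
where $J_j(u):=\iint\varphi(x')\chi'(\sigma)\,u(\Theta(x',\exp(-j\sigma)))\,d\sigma\,dx'$.

\smallskip
\noindent{\bf Step 3: passage to the limit.} The functions $\ue$ stay in a compact subset of $C(\OO)$. Let $u$ be a limit in law along a subsequence. Almost surely, $u$ is bounded and solves $\tr(\overline AD^2u)=0$. By Fatou's theorem, it has nontangential boundary values $u^*$ almost everywhere, and it is their Poisson integral.

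The functional $J_j$ is continuous on $C(\OO)$, and $J_j(u)\to\int\varphi(x')\,u^*(\Theta(x',0))\,dx'$ as $j\to\infty$. So (\ref{trace}) gives $\int\varphi(x')\,(u^*-\gb)(\Theta(x',0))\,dx'=0$ almost surely. Using finitely many charts and countably many $\varphi$, we get $u^*=\gb$. Every limit in law is thus the deterministic Poisson integral of $\gb$, which proves the convergence in probability.\sn

\end{document}
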